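# Squarefree values of quintics, and $k$-free values of polynomials of degree up to $(4-o(1))k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that every integer polynomial of degree at most five with non-zero discriminant takes squarefree values with the conjectured density, with a power saving in the error term. In degree $d$ we prove the same for $k$-free values when $k\ge (d-1)/2$, and also when $k\ge d/4+O(\log^2d)$. For large $d$, the previous range was $k\ge(3d+1)/4$.

## 1. Introduction

Let $f$ be an integer polynomial with non-zero discriminant, let $k\ge2$, and let $\rho(m)$ count the roots of $f$ modulo $m$. It is conjectured that
$$\#\{n\le x: f(n)\text{ is }k\text{-free}\}=x\prod_p\Big(1-\frac{\rho(p^k)}{p^k}\Big)+o(x).\tag{1}$$
Granville [G] deduced this from the $abc$ conjecture. For irreducible $f$ of degree $d$, it is known unconditionally in the following ranges:

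- $k\ge d$ (Estermann [Es] for $d=2$, Ricci [Ri] in general);
- $k=d-1$ (Hooley [Ho], after Erdős [Er]; with a power saving, Reuss [Re]);
- $k\ge(\sqrt2-\frac12)d$ (Nair [N]);
- $k\ge(3d+2)/4$ (Heath-Brown [HB2]), and $k\ge(3d+1)/4$ (Browning [B], using work of Salberger [Sa]).

For the special polynomials $n^d+c$, Heath-Brown [HB4] reached $k\ge(5d+3)/9$. A 2026 preprint of OpenAI [O] announces the squarefree case for quartics. In higher degree the squarefree problem has been studied on average over $f$, most recently in [BS], [So] and [Si]. Our results concern each individual polynomial.

**Theorem 1.** *If $f$ has no irreducible factor of degree greater than $5$, then*
$$\#\{n\le x: f(n)\text{ is squarefree}\}=x\prod_p\Big(1-\frac{\rho(p^2)}{p^2}\Big)+O_{f,\varepsilon}(x^{0.999+\varepsilon}).$$

For example, $n^5+2$ is squarefree for a positive proportion of $n$.

**Theorem 2.** *There is an absolute constant $C$ with the following property. Suppose that the degree $d$ of each irreducible factor of $f$ satisfies*
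$$k\ge\min\Big(\frac{d-1}2,\ \frac d4+C\log^2d\Big).$$
*Then (1) holds with error $O(x^{1-\delta})$ for some $\delta>0$. Moreover, if $\rho'(m)$ counts the roots coprime to $m$, then for every $A>0$*
$$\#\{p\le x:f(p)\text{ is }k\text{-free}\}=\pi(x)\prod_p\Big(1-\frac{\rho'(p^k)}{p^k-p^{k-1}}\Big)+O\Big(\frac x{\log^Ax}\Big).$$

Both theorems follow from a bound for
$$E(x)=\#\{n\le x:\ p^k\mid f(n)\text{ for some prime }p>x^{1/2}\}.$$

**Theorem 3.** *Let $f$ be irreducible of degree $d\ge3$.*

*(a) We have $E(x)\ll x^{\kappa(d)/k+\varepsilon}$, where $\kappa(d)=d/4+O(\log^2d)$ is defined in §6.*

*(b) If $d=5$ and $k=2$, then $E(x)\ll x^{0.999+\varepsilon}$.*

With the explicit values of $\kappa(d)$, we obtain (1) in all degrees up to the following bounds.

| $k$ | 2 | 3 | 4 | 5 | large |
|---|---|---|---|---|---|
| published | 3 | 4 | 5 | 6 | $(4k-1)/3$ |
| with $k=d-2$ (see below) | 4 | 5 | 6 | 7 | $(4k-1)/3$ |
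| this paper | 5 | 7 | 10 | 13 | $4k-O(\log^2k)$ |

We do not obtain squarefree values in degree six or more.

**Method and credit.** Following [N], [HB3] and [Re], we write $n-\theta=\alpha\beta^k$ in the number field of $f$. This gives integer points on a variety of dimension $d+1$. We apply to it the determinant method of Bombieri–Pila [BP] and Heath-Brown [HB1].

The difficulty is to iterate that method down through all dimensions. A subvariety constructed from a modulus may be singular modulo that modulus, which then cannot be reused. Proposition 4 removes this loss by a Ramsey argument. It develops Salberger's idea [Sa] of comparing moduli that differ by one prime. For quintics we also need an archimedean saving, in the spirit of [HB3] and [Re].

I have not had access to the text of [O]. As I recall its abstract, it covers $k=d-2$ for all $d\ge4$, using number field factorization and determinants with adaptively chosen auxiliary primes. That description influenced my starting point. No result of [O] is used here.

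## 2. Reductions

Implied constants may depend on $f$, $k$ and the fixed parameters introduced below. Throughout, $x$ is large.

**Theorem 3 implies Theorems 1 and 2.** A large prime divides at most one irreducible factor of $f$ at any given $n$. So it suffices to bound $E(x)$ for each factor. For factors of degree at most two, $E(x)\ll x^{2/3+\varepsilon}$ is classical [Es]. For the other factors, Theorem 3 and the estimates for $\kappa(d)$ in §6 give $E(x)\ll x^{1-\delta}$.

A squarefree $m>x^{1/4}$ has either a divisor in $(x^{1/4},x^{1/2}]$ or a prime factor exceeding $x^{1/2}$. Also $\rho(m^k)\ll m^\varepsilon$ for squarefree $m$. Hence only $O(x^{3/4+\varepsilon}+E(x))$ integers $n\le x$ have $m^k\mid f(n)$ for such an $m$. For every other $n$, the indicator that $f(n)$ is $k$-free equals
$$\sum_{m\le x^{1/4},\ m^k\mid f(n)}\mu(m).$$
This sum is $O(x^\varepsilon)$ whenever $f(n)\ne0$. Summing over $n$ gives (1) with error $O(x^\varepsilon(x^{3/4}+E(x)))$.

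For prime arguments, use the Siegel–Walfisz theorem when $m\le\log^{2A}x$, and the bound $\rho(m^k)(x/m^k+1)$ for the remaining $m\le x^{1/4}$. ∎

**The variety.** From now on $f$ is irreducible of degree $d\ge3$, with leading coefficient $c$. Let $\theta_0$ be $c$ times a root of $f$, and let $K=\mathbb Q(\theta_0)$.

If $p$ is large and $p^k\mid f(n)$, then $\mathfrak p=(p,cn-\theta_0)$ has norm $p$, and $\mathfrak p^k$ divides $cn-\theta_0$. Write $\mathfrak{pc}=(\beta)$, with $\mathfrak c$ in a fixed set of integral representatives of the ideal classes. By the unit theorem we may assume that all conjugates of $\beta$ have size $\asymp p^{1/d}$. Fix a positive integer $h$ divisible by every $\mathfrak c^k$. Then $\alpha=h(cn-\theta_0)/\beta^k$ is integral.

Rename $hcn$ as $n$ and $h\theta_0$ as $\theta$. With subscripts denoting conjugates,
$$\alpha_i\beta_i^k=n-\theta_i\qquad(1\le i\le d).\tag2$$
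The *rational coordinates* are $n$ and the coordinates of $\alpha,\beta$ in an integral basis. In these, (2) defines a geometrically irreducible variety $X\subset\mathbb A^{2d+1}_{\mathbb Q}$ of dimension $d+1$.

Divide the range of $p$ dyadically. It then suffices to bound the size of a set $S\subset X(\mathbb Z)$ on which
$$|n|\ll x,\qquad|\alpha_i|\ll x^a,\qquad|\beta_i|\asymp x^b,\qquad a+kb=1,\qquad \tfrac1{2d}\le b\le\tfrac1k.$$
Each $n$ occurs at most once in $S$. Each $\beta$ has norm $\pm p\,N\mathfrak c$, and occurs $O(1)$ times because $p^k>x$. All our estimates will be uniform in $b$ and $S$.

## 3. Iterating the determinant method

Fix a small $\eta>0$, and let $\mathcal Q$ be the set of primes in $(x^\eta,2x^\eta]$. These primes divide none of the norms $N\beta$.

A *variety* will mean a $\mathbb Q$-irreducible closed subvariety $Z\subset X$ that meets $S$. Let $W$ be the closure of its image in $\beta$-space. The *rank* of $Z$ is $r=\dim W$.

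Call $Z$ *sparse* if $|S\cap Z|\le x^\eta$. Call it *rich* if it is geometrically irreducible and not sparse. On a rich variety, $r\ge1$, the function $n$ is non-constant, and $\mathbb C(Z)=\mathbb C(W)(n)$. A rich variety is *vertical* if $n$ is transcendental over $\mathbb C(W)$, and *horizontal* otherwise.

We say that $Z$ has *complexity at most $D$* if it is defined by integer polynomials of degree at most $D$ with coefficients at most $x^D$. We use the standard fact that bounded complexity is preserved by intersections, projections, singular loci and passage to components. It follows from elimination theory and Gelfond's bound for the height of a factor of a polynomial.

Let $Z$ be rich. Its *active coordinates* are the rational coordinates of $\beta$ if $Z$ is vertical, and all the rational coordinates if $Z$ is horizontal. Choose a transcendence basis $\xi=(\xi_1,\dots,\xi_r)$ of $\mathbb Q(W)$ among the rational coordinates of $\beta$. Each other active coordinate $y$ satisfies an irreducible integral equation $\Phi_y(\xi,y)=0$ on $Z$. Put
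$$\Delta_Z=\prod_y\partial\Phi_y/\partial y.$$
This polynomial does not vanish identically on $Z$.

Let $Q$ be a product of distinct primes of $\mathcal Q$. A *$Q$-cluster* on $Z$ is a set of points $P\in S\cap Z$ with $\gcd(\Delta_Z(P),Q)=1$ whose active coordinates all agree modulo $Q$. If the complexity of $Z$ and the number of prime factors of $Q$ are bounded, each class of $\beta$ modulo $Q$ contains $O(1)$ maximal clusters. Indeed, modulo each prime, $y$ is a simple root of $\Phi_y(\xi,\cdot)$.

Call $u>0$ *admissible for rank $r$* if for every $D$ there is $D'$ such that the following holds for large $x$. If $Z$ is rich of rank $r$ and complexity at most $D$, and $Q\ge x^u$, then every $Q$-cluster on $Z$ lies in a hypersurface of degree at most $D'$ that does not contain $Z$.

By Cramer's rule, this hypersurface can be taken over $\mathbb Q$ and of bounded complexity.

**Proposition 4.** *Suppose that $u_1\ge\dots\ge u_d$ and that $u_r$ is admissible for rank $r$. Then*
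$$|S|\ll x^{u_1+\dots+u_d+(d+1)^2\eta}.$$

*Proof.* Put $L=\lceil u_1/\eta\rceil+d+2$.

**Construction.** Let $J\subset\mathcal Q$ with $|J|\le L$, let $Q_J$ be its product, and let $C$ be a class of $\beta$ modulo $Q_J$. We define a family $\mathcal Z(J,C)$ by induction on $|J|$. It is the smallest family that contains $X$, contains $\mathcal Z(J',C\bmod Q_{J'})$ for all $J'\subsetneq J$, and contains the components meeting $S$ of the following sets:

1. $Z\cap Z'$ and the singular locus of $Z$, for members $Z,Z'$;
2. $Z\cap\{\Delta_Z=0\}$, for rich members $Z$;
3. $Z\cap H$, for rich members $Z$ of rank $r$ with $|J|\eta\ge u_r$. Here one hypersurface $H$ is chosen, by admissibility, for each maximal $Q_J$-cluster on $Z$ in the class $C$.

Each new member has smaller dimension than the members producing it. Descending induction on dimension shows that the size and complexity of the family are bounded in terms of $L$.

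Let $P\in S$ lie in the class $C$. By rule 1 there is a smallest member $Z(P,J)$ containing $P$, and $P$ is a smooth point of it. Since $P$ is rational, $Z(P,J)$ is geometrically irreducible, and so is sparse or rich. By construction,
$$Z(P,J)\subset Z(P,J')\qquad\text{for }J'\subset J.$$
If $Z=Z(P,J)$ is rich, rule 2 shows that $\Delta_Z(P)$ is a non-zero integer of size $x^{O(1)}$. It is therefore divisible by at most $L_1=O(1)$ primes of $\mathcal Q$.

**Stabilization.** By Ramsey's theorem we can fix $\mathcal Q_0\subset\mathcal Q$ of bounded size with the following property. For each $P$ there is $\mathcal Q_P\subset\mathcal Q_0$ of size $L+L_1$ such that, for $J\subset\mathcal Q_P$ with $|J|\le L$, the dimension of $Z(P,J)$ depends only on $j=|J|$.

Call $j<L$ *stable* if this dimension is the same for $j$ and $j+1$. At most $d+1$ values are unstable.

Let $j$ be stable. Adding one prime of $\mathcal Q_P$ to a $j$-element subset $J$ does not change $Z(P,J)$, because nested irreducible varieties of equal dimension coincide. Any two $j$-element subsets are joined by a sequence of single exchanges. Hence $Z(P,J)$ is the same variety $Z$ for all of them.

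Suppose that $Z$ is rich of rank $r$. We can choose $J$ to avoid the primes dividing $\Delta_Z(P)$. Then $P$ lies in a $Q_J$-cluster on $Z$. If $j\eta\ge u_r$, rule 3 contradicts the minimality of $Z$. Therefore
$$r\le\#\{i:u_i>j\eta\}.\tag3$$

**Counting.** For each $P$ choose a chain $J_0\subset\dots\subset J_L\subset\mathcal Q_P$ with $|J_j|=j$. Some $j\ge u_1/\eta$ is stable, so some $Z(P,J_j)$ is sparse. Let $j_0$ be the first such index, and let $r_j$ be the rank of $Z(P,J_j)$ for $j<j_0$. By (3),
$$\sum_{j<j_0}r_j\le\sum_{i=1}^d\Big(\frac{u_i}\eta+1\Big)+d(d+1).$$
There are $O(1)$ possibilities for the chain, for $j_0$ and for the $r_j$. Fix them.

On a variety of rank $r$ and bounded complexity, any $r+1$ coordinates of $\beta$ satisfy a primitive integral relation of bounded degree. So its integer points give $O(q^r)$ classes of $\beta$ modulo any prime $q$. Thus, given $Z(P,J_j)$ and the class modulo $Q_{J_j}$, there are $O(x^{\eta r_j})$ choices for the next class, and then $O(1)$ choices for the next variety. The final variety contains at most $x^\eta$ points of $S$. Multiplying these bounds proves the proposition. ∎

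## 4. Independent monomials

A *monomial* will mean a monomial in the $\alpha_i$ and $\beta_i$. We write $A$ for its $\alpha$-degree and $B$ for its $\beta$-degree. On $S$ it has size $O(x^{aA+bB})$. Error terms in this section depend only on $d$, $k$ and the complexity bound.

For non-empty $I\subset\{1,\dots,d\}$, use (2) to regard
$$R_I=\mathbb C[\alpha_i,\beta_i:i\in I]$$
as a subring of $\mathbb C[n,\beta_i^{\pm1}:i\in I]$. Order the terms $n^A\beta^e$ first by $A$, then by $\sum e_i$, then lexicographically. The *exponent* of an element is the pair $(A,e)$ of its leading term. For a monomial, $\sum e_i=B-kA$.

By (2), $R_I$ is spanned by the *normal forms*
$$n^j\prod_{i\in I}\alpha_i^{g_i}\beta_i^{h_i},\qquad\text{with }g_i=0\text{ or }h_i<k\text{ for each }i.$$
These have distinct exponents. So they form a basis, and the exponents of all non-zero elements form the semigroup
$$\Gamma=\Big\{(A,e):A\ge\sum\lceil e_i^-/k\rceil\Big\},\qquad e_i^-=\max(-e_i,0).$$
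It is generated by the exponents $[\alpha_i]$ and $[\beta_i]$. For a generator $\gamma$, put $\Gamma(\gamma)=\Gamma\setminus(\gamma+\Gamma)$. In terms of normal forms,
$$\Gamma([\alpha_i])=\{j=g_i=0\},\qquad\Gamma([\beta_i])=\{j=h_i=0\}.\tag4$$

**Lemma 5.** *Suppose that the image $Z_I$ of a rich variety $Z$ in $\operatorname{Spec}R_I$ has dimension $|I|$. Then its ideal is generated by one element $G$. Write the exponent of $G$ as a sum $\gamma_1+\dots+\gamma_m$ of generators. Then monomials with distinct exponents in the disjoint union*
$$\bigsqcup_{j=1}^m\big(\gamma_1+\dots+\gamma_{j-1}+\Gamma(\gamma_j)\big)$$
*are linearly independent on $Z$.*

*Proof.* The $\theta_i$ are distinct, so $R_I/(\beta_i)\cong\mathbb C[\alpha_i,\beta_j^{\pm1}:j\ne i]$. Thus each $\beta_i$ is prime. Inverting these primes gives a Laurent polynomial ring. By Nagata's criterion, $R_I$ is a unique factorization domain.

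The ideal of $Z_I$ is a prime of height one, so it is principal. The exponents of its non-zero elements lie in $\gamma_1+\dots+\gamma_m+\Gamma$. The displayed union is the complement of this set in $\Gamma$. ∎

Call a linear subspace $V\subset\mathbb C^d$ of dimension $m$ *uniform* if any $m$ of the coordinates $\beta_i$ are linearly independent on it.

**Lemma 6.** *Let $V$ be uniform of dimension $m\ge2$, and let $A,B\ge kd$. There is a set of*
$$\sum_{j<m}\binom{d-1}j\frac{(kA)^jB^{m-1-j}}{j!\,(m-1-j)!}+O((A+B)^{m-2})$$
*vectors $e$, with $(A,e)\in\Gamma$ and $\sum e_i=B-kA$, such that the $\beta^e$ are linearly independent on $V$.*

*Proof.* Put $z_i=\beta_i/\beta_1$. For each $J\subset\{2,\dots,d\}$ with $|J|<m$, fix a disjoint $J'\subset\{2,\dots,d\}$ with $|J|+|J'|=m-1$. Take the functions
$$\beta_1^{B-kA}\prod_{i\in J}z_i^{-m_i}\prod_{i\in J'}z_i^{m_i},$$
where $m_i\ge1$ on $J$, $m_i\ge0$ on $J'$, and
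$$\sum_Jm_i\le kA-kd,\qquad\sum_{J'}m_i\le B-kd.$$
Their number is as stated. They satisfy $\sum e_i^-\le kA-kd$, so $(A,e)\in\Gamma$.

Suppose there is a linear relation, and choose $J$ maximal among the sets occurring in it. The $z_i$ with $i\in J\cup J'$ are affine coordinates on $V\cap\{\beta_1=1\}$. At a general point of $\{z_i=0:i\in J\}$, every other $z_i$ is non-zero. In the Laurent expansion at that point, only the terms belonging to $J$ are polar in all the $z_i$ with $i\in J$. These terms are distinct Laurent monomials in the coordinates, so they cannot cancel. ∎

For $d=5$ we use the following observation.

> **(U)** A matroid on five elements that is invariant under a transitive group is uniform.

Indeed, in positive rank there are no loops. In rank two the parallel classes form a system of blocks, so they are singletons. Ranks at least three follow by duality.

Galois conjugation permutes the $\beta_i$ transitively. So (U) applies to linear dependence of the $\beta_i$ on any subspace defined over $\mathbb Q$, and to their algebraic dependence on any rich variety.

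Given $\mu=(\mu_0,\dots,\mu_r)$, put
$$F(s,t)=\sum_{j=0}^r\binom rj\mu_js^jt^{r-j}.$$
A vertical variety $Z$ of rank $r$ has *profile* $\mu$ if there is a family of monomials, linearly independent on $Z$, with the following property. For $A,B$ larger than a constant, at least
$$F(kA,B)/r!-O((A+B)^{r-1})$$
of its members have $\alpha$-degree $A$ and $\beta$-degree at most $B$.

**Lemma 7.** *A vertical variety $Z$ of rank $r$ has the following profiles.*

1. *If $r=d$, then $\mu_j=\binom{d-1}j$.*
2. *If $r<d$, then $\mu_j=\binom rj$. If moreover $W$ is not an affine subspace, then $\mu_j=2\binom rj$.*
3. *If $d=5$, $r\ge2$ and $W$ is an affine subspace, then $\mu_j=\binom4j$ for $j<r$, and $\mu_r=0$.*
4. *If $d=5$ and $W$ is an affine subspace not containing $0$, then $\mu_j=\binom4j$ for all $j\le r$.*

*In cases 1 and 3, the count is an asymptotic equality.*

*Proof.* For case 2, choose $r$ of the $\beta_i$ that are algebraically independent on $Z$. Let $I$ consist of these indices and one more. The image of $W$ in $\mathbb C^I$ is a hypersurface. If $W$ is not an affine subspace, choose the last index so that this hypersurface has degree at least two.

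The generator $G$ of Lemma 5 divides the equation of the hypersurface, so it is a polynomial in the $\beta_i$ alone. Its exponent is thus a sum of at least one, respectively two, generators $[\beta_i]$.

By (4), the elements of $\Gamma([\beta_i])$ with $\alpha$-degree $A$ correspond to the $e\in\mathbb Z^{I\setminus\{i\}}$ with $\sum\lceil e_j^-/k\rceil\le A$. Their $\beta$-degree is $\sum\max(e_j,0)+O(1)$. Counting orthant by orthant gives the profile $\binom rj$ for each generator.

In the other cases, since $n$ is transcendental over $\mathbb C(W)$, it suffices that for each $A$ the leading coefficients $\beta^e$ be independent on $W$.

For cases 1 and 3, apply Lemma 6 to the direction space $V$ of $W$, and take the union over $B$. The part of highest degree in a relation on $W$ would give a relation on $V$.

For case 4, let $V$ be the span of $W$, which has dimension $r+1$. A homogeneous function that vanishes on $W$ vanishes on $V$. So Lemma 6 supplies the required number of independent functions in each single degree $B$. Now choose a basis greedily, in order of increasing $B$. ∎

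## 5. The determinant estimates

Take $N$ monomials $M_j$ that are independent on $Z$, and points $P_1,\dots,P_N$ of a $Q$-cluster. Put $\mathcal D=\det(M_j(P_i))$. If all such determinants vanish, some linear combination of the $M_j$ vanishes on the cluster but not on $Z$. This is what admissibility requires.

The number $\mathcal D$ is an algebraic integer. Its conjugates are determinants of the same kind, with the indices of the $\alpha_i,\beta_i$ permuted. Our estimates depend only on the bidegrees $(A,B)$, so they apply to all conjugates.

We expand each column in a common list of functions. By multilinearity, only terms that use a different function in each column survive. We then use the following count. For fixed $v_1,\dots,v_r>0$ and any $N$ distinct pairs $(l,\tau)\in\{0,\dots,H-1\}\times\mathbb Z_{\ge0}^r$,
$$\operatorname{mean}(v\cdot\tau)\ge\Big(\frac r{r+1}-o(1)\Big)\Big(\frac{r!\,v_1\cdots v_r\,N}H\Big)^{1/r}\tag5$$
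as $N/H\to\infty$. This holds because the mean is least when the pairs fill $H$ copies of a simplex.

Below, $T$ is chosen large in terms of the complexity bound, and then $x$ is taken large in terms of $T$. The symbol $o(1)$ refers to $T\to\infty$.

Let $q$ be a prime dividing $Q$. By Hensel's lemma, each active coordinate is given on the cluster by a power series in $\xi-\xi(P_1)$ with coefficients in $\mathbb Z_q$. The $\beta_i$ are units at every place above $q$.

### Vertical varieties

Suppose that $Z$ has profile $\mu$. Choose a positive, non-increasing linear function $\varphi$ on $[0,1]$, and let
$$\Omega=\{(s,t):0\le s\le1,\ 0\le t\le\varphi(s)\}.$$
Define $\nu,\bar s,\bar t$ by
$$\nu=\int_0^1F(s,\varphi(s))\,ds,\qquad\nu\bar s=\int_0^1sF(s,\varphi(s))\,ds,\qquad\nu\bar t=\iint_\Omega t\,\partial_tF\,ds\,dt,$$
and put $w=\max(\bar s,\bar t)$.

For each $A\le T/k$, take from the family as many monomials as the profile guarantees for $B=T\varphi(kA/T)$, choosing those of least $\beta$-degree. Then
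$$N=(\nu+o(1))\frac{T^{r+1}}{k\,r!}.$$
The mean of $kA/T$ is $\bar s+o(1)$, and the mean of $B/T$ is at most $\bar t+o(1)$. Since $a+kb=1$, every conjugate of $\mathcal D$ is
$$\ll x^{NT(w/k-g+o(1))}\tag6$$
with $g=0$. In §7 we obtain (6) with $g>0$.

On the cluster, each monomial is a series in the functions $n^l(\xi-\xi(P_1))^\tau$ with $l\le T/k$, and its coefficients are $q$-adically integral. By (5), $\mathcal D$ is divisible by $Q^m$ with
$$m\ge\Big(\frac r{r+1}\nu^{1/r}-o(1)\Big)NT.$$
Taking norms, we find that $\mathcal D=0$ for $Q\ge x^u$ provided that
$$\frac r{r+1}\,\nu^{1/r}u+g>\frac wk.\tag7$$
When $g=0$, this reads
$$u>\vartheta/k,\qquad\text{where }\ \vartheta=\frac{(r+1)w}{r\,\nu^{1/r}}.$$

We need the following values. They are integrals of polynomials with rational coefficients, rounded to five decimal places. The last column is an upper bound.

| row | $\mu$ | $\varphi(s)$ | $\nu$ | $\nu\bar s$ | $\nu\bar t$ | $\vartheta\le$ |
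|---|---|---|---|---|---|---|
| 1 | (1,1) | $1.5$ | 2 | 1.08333 | 1.125 | 0.5625 |
| 2 | (1,2,1) | $1.4-0.8s$ | 3.12 | 1.71 | 1.56 | 0.466 |
| 3 | (1,3,3,1) | $1.4-0.8s$ | 7.35 | 4.2756 | 4.23144 | 0.399 |
| 4 | (1,4,6,4,1) | $1.4-0.8s$ | 18.51072 | 11.29056 | 11.4624 | 0.374 |
| 5 | (1,4) | $2$ | 4 | 2.33333 | 2 | 0.292 |
| 6 | (1,4,6) | $1.5$ | 10.25 | 6.625 | 6.75 | 0.309 |
| 7 | (1,4,6,0) | $1.4-0.8s$ | 10.68 | 6.4496 | 5.97464 | 0.366 |
| 8 | (1,4,0) | $1.4-0.8s$ | 4.52 | 2.52667 | 2.34667 | 0.395 |
| 9 | (1,4,6,4,1,0) | $1.24-0.68s$ | 19.97602 | 12.24405 | 12.21625 | 0.405 |

### Horizontal varieties

Give a monomial the weight $a'A+bB$, where $a'=\max(a,1/100)$. Say that $Z$ has *volume at least $\mathcal V$* if, for all $T\ge1$, the monomials of weight at most $T$ span a space of dimension at least $\mathcal VT^r/r!-O(T^{r-1})$ on $Z$.

A greedy choice then gives $N=(\mathcal V+o(1))T^r/r!$ independent monomials of mean weight at most $(\frac r{r+1}+o(1))T$. All coordinates are now active, so (5) applies with $H=1$. Hence $\mathcal D=0$ for $Q\ge x^u$ provided that
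$$u>\mathcal V^{-1/r}.\tag8$$

**Lemma 8.** *For a horizontal variety of rank $r\ge2$, we may take*
$$k\,\mathcal V^{-1/r}\le\max_{0\le a\le1}a^{1-1/r}(1-a).$$
*The right side is at most $4^{1/r-1}$. It is less than $0.385$ for $r=2$, and less than $0.326$ for $r\ge3$.*

*Proof.* Let $I$ index $r$ algebraically independent $\beta_i$. The generator $G$ in Lemma 5 must involve $n$, so its exponent contains some $[\alpha_i]$. By (4), the set $\Gamma([\alpha_i])$ contributes volume
$$\frac1b\Big(\frac1b+\frac k{a'}\Big)^{r-1}.$$
If $a'=a$, this is $b^{-1}(ab)^{1-r}$, which gives the claim. Otherwise it is at least $(10k)^r$, which is better. The maximum in the statement is attained at $a=(r-1)/(2r-1)$. ∎

**Lemma 9.** *A horizontal curve has volume at least $2k$. If $d=5$ and $k=2$, it has volume at least $6$.*

*Proof.* On the smooth projective model of $Z$, let $m_\alpha$ and $m_\beta\ge1$ be the degrees of general linear combinations of the $\alpha_i$ and of the $\beta_i$. If $\zeta$ is such a combination, of degree $m\ge1$, then $\mathbb C(Z)$ has a basis over $\mathbb C(\zeta)$ consisting of $m$ monomials of bounded degree. Multiplying these by powers of $\zeta$, we may take
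$$\mathcal V=\max(m_\beta/b,\ m_\alpha/a').$$

Suppose first that $m_\beta=1$. Then $Z$ is birational to the line $W$, which we parametrize by a rational coordinate $y$ of $\beta$. Each rational coordinate of $\alpha$ is a quotient of coprime integer polynomials in $y$, of bounded degree and height $x^{O(1)}$. At each point of $S\cap Z$, the value of the denominator divides a fixed non-zero integer of size $x^{O(1)}$. If some denominator were non-constant, the divisor bound would make $Z$ sparse.

So the $\alpha_i$ and $n$ are polynomials in $y$. By conjugacy, every $\beta_i$ has degree one. At its zero, $n=\theta_i$ and $dn/dy$ vanishes to order at least $k-1$. These $d$ zeros are distinct, so $\deg n\ge d(k-1)+1$. Hence $m_\alpha\ge(d-1)(k-1)\ge k$, and
$$\mathcal V\ge k+m_\alpha\ge d(k-1)+1.$$
This proves both claims when $m_\beta=1$.

If $m_\beta\ge2$, then $\mathcal V\ge2k$. Now let $d=5$ and $k=2$. We have $b\le1/2$ and $\min(a',b)\le1/3$. So $\mathcal V\ge6$ unless $m_\beta=2$ and $m_\alpha\le1$. We show that this cannot happen.

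If $m_\alpha=0$, every $n-\theta_i$ is a square in $\mathbb C(Z)$. Then $n$ has degree at least $32$, whereas (2) shows that its degree is at most $4$.

If $m_\alpha=1$, the model is $\mathbb P^1$ and the $\alpha_i$ are polynomials of degree at most one. Thus $n-\theta_i$ can have odd order only at $\infty$ and at the zero of $\alpha_i$. Let $m=\deg n$. The five fibres $n=\theta_i$ contain at most six points of odd multiplicity in total. The Riemann–Hurwitz formula gives $(5m-6)/2\le2m-2$, so $m\le2$.

If $m=2$, at least three of these fibres are unramified, and each of them would have to contain $\infty$. If $m=1$, the pole of $n$ must be $\infty$. Then each $\beta_i^2$ has degree at most one, and so is constant. Both are impossible. ∎

## 6. Proof of Theorem 3(a)

Take $\varphi\equiv1$ and apply Vandermonde's identity. The profile $\binom rj$ has
$$\nu=\frac1{r+1}\binom{2r+1}r,\qquad\bar s=\frac{r^2+2r+2}{(r+2)^2},\qquad\bar t=\frac r{r+2}.$$
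The profile $\binom{d-1}j$, in rank $d$, has
$$\nu=\mathrm{Cat}_d=\frac1{d+1}\binom{2d}d,\qquad\bar s=\bar t=\frac{d^2+d+1}{(d+1)(d+2)}.$$
Accordingly, put $(c_1,c_2,c_3,c_4)=(0.5625,\,0.466,\,0.399,\,0.374)$, and define
$$c_r=\max\left\{4^{1/r-1},\ \frac{(r+1)(r^2+2r+2)}{r(r+2)^2}\left(\frac1{r+1}\binom{2r+1}r\right)^{-1/r}\right\}\quad(r\ge5),$$
$$c_d^*=\max\left\{4^{1/d-1},\ \frac{d^2+d+1}{d(d+2)}\,\mathrm{Cat}_d^{-1/d}\right\},$$
$$\kappa(d)=\sum_{r=1}^d\max(c_r,\dots,c_{d-1},c_d^*).$$
The term $r=d$ in the last sum is $c_d^*$.

By Lemmas 7–9, conditions (7) and (8), and rows 1–4 of the table, every $u>c_r/k$ is admissible for rank $r<d$. Every $u>c_d^*/k$ is admissible for rank $d$. Proposition 4 gives $|S|\ll x^{\kappa(d)/k+\varepsilon}$.

By Stirling's formula, $c_r$ and $c_r^*$ are $\frac14+O(r^{-1}\log 2r)$. Hence $\kappa(d)=d/4+O(\log^2d)$. ∎

Direct evaluation gives $c_5<0.3802$, $c_6<0.3644$, $c_7<0.3527$, and the following bounds.

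| $d$ | 3 | 4 | 5 | 6 | 7 | 10 | 12 | 13 |
|---|---|---|---|---|---|---|---|---|
| $\kappa(d)<$ | 1.58 | 1.94 | 2.29 | 2.62 | 2.96 | 3.96 | 4.60 | 4.92 |

For $r\ge8$, both $c_r$ and $c_r^*$ are at most $\mathrm{Cat}_r^{-1/r}\le1430^{-1/8}<0.404$. So for $d\ge8$,
$$\kappa(d)<1.03+0.404(d-2)<(d-1)/2.$$
Thus $\kappa(d)<k$ whenever $k\ge\max(2,(d-1)/2)$, except when $(d,k)=(5,2)$.

## 7. Proof of Theorem 3(b)

Let $d=5$ and $k=2$, and put
$$u=0.167,\qquad v=0.04,\qquad v'=0.004.$$
View $\beta$ as a vector in $\mathbb R^5$. Divide $S$ into $O(x^{4v+v'})$ cells. In each cell, the direction of $\beta$ is fixed to within $x^{-v}$, and its length to within a factor $1+x^{-v'}$. Replace $S$ by one cell.

We will show that $u$ is admissible for every rank. Proposition 4 then proves the theorem, because
$$5u+4v+v'=0.999.$$

### 7.1 Horizontal varieties

Lemmas 8 and 9 and condition (8) cover ranks $1,3,4,5$. The next lemma covers rank two.

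**Lemma 10.** *A horizontal surface $Z$ has volume at least $36$.*

*Proof.* By the proof of Lemma 8, we may assume that $a'=a$. By (U), any two of the $\beta_i$ are algebraically independent on $Z$. So Lemma 5 applies to every pair $I=\{i,j\}$, and the exponent of $G$ contains an $\alpha$-generator.

Each $\alpha$-generator contributes volume $1/(ab^2)\ge27$, and each $\beta$-generator contributes $1/(a^2b)$. Their sum is $(a+b)/(ab)^2$, which is at least $36$. Indeed, for $a\ge1/8$ we have $a+b\ge9/16$ and $ab\le1/8$, while for $a<1/8$ we have $a+b\ge1/2$ and $ab<1/16$.

We are therefore done if the exponent of $G$ is a sum of at least two generators. We are also done if some $\beta_l\notin\mathbb C(Z_I)$, since multiplying our monomials by $1$ and $\beta_l$ doubles the volume.

In the remaining case, every pair has $\mathbb C(Z)=\mathbb C(Z_I)$ and satisfies a relation
$$\lambda\alpha_i+\lambda'\alpha_j=G_0(\beta_i,\beta_j).$$
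Here $G_0$ is a polynomial, and $(\lambda,\lambda')\ne(0,0)$ are constants depending on the pair. By (2),
$$n-\theta_j=\frac{\beta_j^2\,\big(G_0\beta_i^2+\lambda(\theta_i-\theta_j)\big)}{\lambda\beta_j^2+\lambda'\beta_i^2}.\tag9$$
Hence $\mathbb C(Z)=\mathbb C(\beta_i,\beta_j)$. Over $\mathbb C(\beta_i)$, this is the function field of a projective line, on which each $\beta_j$ with $j\ne i$ is a coordinate.

If $\lambda\lambda'\ne0$, then on this line $n$ has two simple poles $\beta_j=\pm c\beta_i$, with $c\in\mathbb C^*$. Its only other possible pole is $\beta_j=\infty$. If $\lambda\lambda'=0$, then $n\in\mathbb C[\beta_i,\beta_j]$, so $n$ has at most one pole. Pairs that share an index are therefore of the same kind, and so all pairs are. We rule out both kinds.

*Suppose that $\lambda\lambda'\ne0$ for all pairs.* Take $i=1$. If $n$ has only two poles, it has degree two. But by (9) it ramifies over the four values $\theta_2,\dots,\theta_5$, which is impossible.

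If $n$ has three poles, two of the coordinates $\beta_2,\dots,\beta_5$ are infinite at the same one. They are then related by an affine map taking $\{\pm c\beta_1\}$ to $\{\pm c'\beta_1\}$. So their ratio is constant, contradicting their independence.

*Suppose that $\lambda\lambda'=0$ for all pairs.* We have $n\notin\mathbb C(\beta_i)$, since otherwise conjugacy would put $n$ in every $\mathbb C(\beta_j)$ and make it constant. So over $\mathbb C(\beta_i)$ the function $n$ has exactly one pole, which is the pole of each other $\beta_j$. Those coordinates are therefore affine functions of one another over $\mathbb C(\beta_i)$.

Taking $i=1$ and $i=2$ gives, for each $l\ge3$,
$$\beta_l=e_0+e_1\beta_1+e_2\beta_2+e_3\beta_1\beta_2$$
with constant coefficients. Taking $i=l$ gives $e_3=0$.

Thus $W$ is a plane, $n$ is a polynomial on it, and any two of the lines $\beta_i=0$ meet. For each pair, $\beta_i$ divides $n-\theta_i$ or $\beta_j$ divides $n-\theta_j$. So this divisibility holds for at least two indices $i,j$. Where their lines meet we get $\theta_i=\theta_j$, a contradiction. ∎

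### 7.2 Archimedean savings

Let $Z$ be vertical, and let $\beta^\circ$ be the value of $\beta$ at one point of the cluster. Throughout the cell,
$$\beta_i=\beta_i^\circ\lambda(1+z_i),\qquad z_1=0,\qquad z_i\ll x^{-v},\qquad\lambda-1\ll x^{-v'}.$$
A monomial of bidegree $(A,B)$ is $\beta^e$ times a fixed polynomial of degree $A$ in $n$. Put $\sigma=B-2A$. Since $b\sigma+A=aA+bB$, the monomial equals
$$x^{aA+bB}\,\lambda^\sigma\prod_i(1+z_i)^{e_i}\sum_{l=0}^AC_l\,x^{-(A-l)}(n/x)^l,\tag{10}$$
where the $C_l=O_T(1)$ do not depend on the point.

**Lemma 11.** *If $W$ is an affine subspace, then (6) holds with*
$$g=\frac r{r+1}\,\nu^{1/r}(v'v^{r-1})^{1/r}.$$
*So (7) holds if $u+(v'v^{r-1})^{1/r}>\vartheta/2$.*

*Proof.* The quantities $y_1=\lambda-1$ and $y_i=\lambda z_i$ for $i\ge2$ are affine coordinates centred at $\beta^\circ$. In these coordinates $W$ is a linear subspace. Choose $r$ of them corresponding to a Plücker coordinate of $W$ of largest modulus. On $W$ the others are linear combinations of these, with coefficients of modulus at most $1$.

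Expand (10) in the functions $(n/x)^ly^\tau$ of the chosen coordinates. Each chosen coordinate is $O(x^{-v'})$, and at least $r-1$ of them are $O(x^{-v})$. Now apply (5). ∎

Let $\Omega^+$ be the union of $\Omega$ and the triangle with vertices $(0,0)$, $(1,0)$, $(\frac12,-\frac12)$. Put
$$\omega=\iint_{\Omega^+}(s+t)^r\,ds\,dt=\frac1{r+1}\int_0^1(s+\varphi(s))^{r+1}ds-\frac1{2(r+1)(r+2)}.$$

**Lemma 12.** *Suppose that $W$ is a linear subspace through $0$, of dimension $r\ge2$. Use the monomials of Lemma 7(3) with $(2A/T,B/T)\in\Omega$. Then for any $0<c\le1/(4v)$, (6) holds with*
$$g=v\big(c(\bar s+\bar t)-c^r\omega/\nu\big).$$

*Proof.* The vector $(z_2,\dots,z_5)$ now lies in a linear space of dimension $r-1$. Choose $r-1$ coordinates on it as in Lemma 11. Expand (10) in the bounded functions
$$(n/x)^l\lambda^\sigma(x^vz)^\tau,\qquad\tau\in\mathbb Z_{\ge0}^{r-1}.$$
Relative to the trivial bound $x^{aA+bB}$, the term $(l,\sigma,\tau)$ saves a factor $x^{A-l+v|\tau|}$.

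Put $\psi(l,\sigma)=c(4l+\sigma)_+$, where $y_+=\max(y,0)$. Since $4cv\le1$,
$$\frac{A-l}v+|\tau|\ \ge\ \psi(A,\sigma)-\big(\psi(l,\sigma)-|\tau|\big)_+.\tag{11}$$
We sum (11) over the columns of a surviving term of the determinant. The counts in Lemma 7(3) are asymptotic equalities, so
$$\sum\psi(A,\sigma)=c\sum(2A+B)=\big(c(\bar s+\bar t)+o(1)\big)NT.$$

The triples $(l,\sigma,\tau)$ in a surviving term are distinct. For fixed $(l,\sigma)$,
$$\sum_\tau(\psi-|\tau|)_+=\psi^r/r!+O(T^{r-1}).$$
The point $(s,t)=(2l/T,(\sigma+2l)/T)$ has $s\ge0$, and is obtained from a point of $\Omega$ by moving in the direction $(-1,-1)$. So it lies in $\Omega^+$ whenever $\psi(l,\sigma)>0$, and then $\psi(l,\sigma)=cT(s+t)$. The subtracted terms in (11) therefore total at most
$$(c^r\omega+o(1))\frac{T^{r+2}}{2\,r!}=\big(c^r\omega/\nu+o(1)\big)NT.$$
This proves the lemma. ∎

### 7.3 Vertical varieties

It remains to verify (7) in every case.

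**$W$ is not an affine subspace.** Then $r\le4$, and Lemma 7(2) doubles the profiles in rows 1–4. This divides $\vartheta$ by $2^{1/r}$. In all four cases the resulting value of $\vartheta/2$ is less than $0.165<u$.

**$W$ is an affine subspace, $r\le2$ and $0\notin W$.** By Lemma 7(4) and rows 5 and 6, we have $\vartheta/2<0.155<u$.

**$W$ is an affine subspace and $r=3$ or $4$.** Apply Lemma 11, with rows 7 and 4 respectively:
$$u+(v'v^2)^{1/3}>0.185>0.366/2,\qquad u+(v'v^3)^{1/4}>0.189>0.374/2.$$

**$W$ is a line through $0$.** Each $\beta$ is an integer multiple $m\beta^*$ of a fixed primitive vector. Since $m^5$ divides $p\,N\mathfrak c$, the integer $m$ is bounded. So $Z$ is sparse, and this case does not occur.

**$W$ is a plane through $0$.** Apply Lemma 12 with row 8 and $c=2.2$. Here $\omega=1.08833\ldots$, which gives $g>0.048$. Hence
$$\tfrac23\nu^{1/2}u+g>0.236+0.048=0.284>0.280>w/2.$$

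**$W$ is the whole space, so $Z=X$.** Apply Lemma 12 with row 9 and $c=1.39$. Here
$$F=t^5+20st^4+60s^2t^3+40s^3t^2+5s^4t,$$
$$\nu^{1/5}>1.82,\qquad\bar s=0.61293\ldots,\qquad\bar t=0.61154\ldots,\qquad\omega=1.32561\ldots.$$
These give $g>1.357\,v>0.0542$. Hence
$$\tfrac56\nu^{1/5}u+g>0.2532+0.0542=0.3074>0.3065>w/2.$$

Thus $u$ is admissible for every rank, uniformly in the cell. By Proposition 4, each cell contains $O(x^{0.835+36\eta})$ points. Summing over the $O(x^{0.164})$ cells and the dyadic ranges of $p$, and taking $\eta$ small, gives $E(x)\ll x^{0.999+\varepsilon}$. This completes the proofs of Theorems 1, 2 and 3. ∎
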